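# Dedekind's conjecture for quintic fields and the adjoint $L$-function of $GL(5)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\zeta_E(s)/\zeta_F(s)$ is entire for every quintic extension $E/F$ of number fields, together with the analogue twisted by any Hecke character. This gives Artin's conjecture for the four-dimensional irreducible representations of $A_5$ and $S_5$ over every number field, with no condition at infinity. We deduce that the complete adjoint $L$-function of every cuspidal representation of $GL(5)$ is entire. The proof realizes $\zeta_E/\zeta_F$ as a Fourier coefficient of an Eisenstein series on $E_8$.

## 1. Introduction

Let $F$ be a number field with adele ring $\mathbb A$, and let $\chi$ be a unitary Hecke character of $F$. We write $\Lambda$ for an $L$-function completed at all places.

The conjectures of Artin and Langlands predict that complete $L$-functions have no poles in the critical strip. Miller and Schmid [MS] studied this for the exterior square. We study it for the quotients
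$$\Lambda(s,\rho_E\otimes\chi)=\frac{\Lambda(s,\chi\circ N_{E/F})}{\Lambda(s,\chi)},\qquad \Lambda(s,\pi,\mathrm{Ad}\otimes\chi)=\frac{\Lambda(s,\pi\times\tilde\pi\otimes\chi)}{\Lambda(s,\chi)}.$$
Here $E/F$ is a finite extension, $\rho_E=\mathrm{Ind}_E^F1-1$, and $\pi$ is a unitary cuspidal representation of $GL_n(\mathbb A)$. For $\chi=1$, holomorphy of the first quotient is Dedekind's conjecture.

**Previous results.** Dedekind's conjecture is known when $E/F$ is Galois (Aramata, Brauer) or has solvable Galois closure (Uchida, van der Waall). The twisted versions are in [MR].

The first open case has been that of non-solvable quintic extensions. The known instances come from the modularity of odd icosahedral representations [KW, Ki, Cal]. Over $\mathbb Q$ this requires $E$ to have exactly one real place. For almost all fields, holomorphy is known near $\mathrm{Re}\,s=1$ [LTZ].

The adjoint $L$-function is known to be entire for $n=2$ (Shimura, Gelbart–Jacquet) and for $n=3,4$ (Yang [Y2]). Jacquet and Zagier [JZ] suggested that the two problems are equivalent, and Yang [Y1] proved that the adjoint case implies Dedekind's conjecture. In the other direction, Flicker [Fl] considered $\pi$ with a supercuspidal component; see [Y1] for the status of that argument.

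**New results.**

**Theorem 1.** *Let $E/F$ be any extension of degree $5$. Then $\Lambda(s,\rho_E\otimes\chi)$ is holomorphic in $0<\mathrm{Re}\,s<1$. It is entire if $\chi=1$ or if $E/F$ is not cyclic.*

In particular, Artin's conjecture holds for the four-dimensional irreducible representations of every $A_5$- or $S_5$-extension, including the totally real ones.

**Theorem 2.** *(a) Suppose that $\Lambda(s,\rho_E\otimes\chi)$ is holomorphic in $0<\mathrm{Re}\,s<1$ whenever $[E:F]\le n$. Then so is $\Lambda(s,\pi,\mathrm{Ad}\otimes\chi)$, for every unitary cuspidal representation $\pi$ of $GL_n(\mathbb A)$.*

*(b) This conclusion holds unconditionally for $n=5$, and $\Lambda(s,\pi,\mathrm{Ad})$ is then entire.*

We do not prove that $\rho_E$ is automorphic. Nor do we treat the icosahedral representations of dimension 2 or 3, or the five-dimensional representations of $S_5$.

**Method.** Jiang and Rallis [JR] obtained $\zeta_E/\zeta_F$ for cubic $E$ as a Fourier coefficient on $G_2$, and hoped that the approach would extend to degree 5. Ginzburg and Hundley [GH] used an Eisenstein series on $E_8$ to construct an integral aimed at the adjoint $L$-function of $GL(5)$.

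Two things are needed to carry out the Jiang–Rallis programme. The first is the value of a $104$-dimensional $p$-adic integral, which we obtain from an extremal property of its roots (§3). The second is the absence of poles of the Eisenstein series for arbitrarily ramified data (§4). Theorem 2 is proved in §6. It uses the open orbit underlying the pairing of [MS], and their device of ordering the inducing characters.

## 2. The parabolic subgroup

Let $G$ be the split group of type $E_8$ over $\mathbb Z$, with split torus $T$, Borel subgroup $B$, roots $\Phi$ and Weyl group $W$. We identify roots with coroots. Fix a representative $w_0\in G(\mathbb Z)$ of the longest element $-1\in W$.

Let $P=MN$ be the maximal parabolic with $M^{\rm der}=SL_4\times SL_5$. Let $\omega$ be its fundamental weight, viewed both as a character of $P$ and as a central cocharacter of $M$. Then
$$(\omega,\omega)=20,\qquad \dim N=104,\qquad \delta_P=|\omega|^{11}.$$
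Let $\rho_M$ be the half-sum of the positive roots of $M$. Let $W^M$ be the set of elements of $W$ that keep these roots positive.

A root $\beta$ has *degree* $j=(\omega,\beta)$ and *level* $\ell=(\rho_M,\beta)$. Write $\mathfrak g=\bigoplus\mathfrak g_j$ for the grading by degree. Under a principal $\mathfrak{sl}_2$ of $M$, the space $\mathfrak g_j$ splits into irreducible modules of the following dimensions $d$.

| $j$ | $\mathfrak g_j$ | $d$ |
|---|---|---|
| 1 | $V_4\otimes\wedge^2V_5$ | 10, 8, 6, 6, 4, 4, 2 |
| 2 | $\wedge^2V_4\otimes\wedge^4V_5$ | 9, 7, 5, 5, 3, 1 |
| 3 | $\wedge^3V_4\otimes V_5$ | 8, 6, 4, 2 |
| 4 | $\wedge^3V_5$ | 7, 3 |
| 5 | $V_4$ | 4 |

Sums and products over $(j,d)$ run over these twenty pairs. Each pair accounts for one root of each level $-\frac{d-1}2,\dots,\frac{d-1}2$. In particular $\ell\in\frac j2+\mathbb Z$. We have
$$\sum j=44,\qquad \sum\frac{d+1}2=62,\qquad d\ge j-1,\tag{1}$$
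and the equality $d=j-1$ occurs exactly once for each of $j=2,3,4,5$.

**Quintic algebras.** Using the invariant form $\langle\,,\rangle$, an element $e\in\mathfrak g_{-1}=\mathfrak g_1^*$ is a linear map $u\mapsto e(u)$ from $V_4$ to alternating forms on $V_5$. The group $M$ has an open orbit on $\mathfrak g_{-1}$, whose elements we call *generic*. We use the following facts from [WY, Bh].

- For generic $e$, the map $u\mapsto e(u)$ is injective, and $Z_e=\{[u]\in\mathbb P^3:\operatorname{rank}e(u)=2\}$ consists of five points.
- The stabilizer of $e$ in $M$ is the full symmetric group of $Z_e$.
- For every étale quintic $F$-algebra $E$, there is a generic $e\in\mathfrak g_{-1}(F)$ with $Z_e\cong\operatorname{Spec}E$.

Generic elements lie in the distinguished nilpotent orbit $\mathcal O=E_8(a_7)$, of dimension $208$. Their Jacobson–Morozov parabolic is the opposite parabolic $\bar P$.

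**Lemma 2.1.** *Let $e$ be generic and let $\mathfrak p'$ be a conjugate of $\mathfrak p$. If $\langle e,\mathfrak n\cap\mathfrak p'\rangle=0$, then $\mathfrak p'$ is opposite to $\mathfrak p$.*

*Proof.* Let $\mathfrak n'$ be the nilradical of $\mathfrak p'$. Since $(\mathfrak n\cap\mathfrak p')^\perp=\mathfrak p+\mathfrak n'$, the space $\mathfrak n'$ meets $e+\mathfrak p$.

Every element of $e+\mathfrak p$ is $N$-conjugate into the Slodowy slice at $e$ [GG]. This slice meets $\overline{\mathcal O}$ only in $e$, and $\mathfrak n'\subset\overline{\mathcal O}$. After conjugating $\mathfrak p'$ by $N$, we may therefore assume $e\in\mathfrak n'$.

Write $\mathfrak p'=g\bar{\mathfrak p}$. By Richardson's theorem, $g^{-1}e\in\bar{\mathfrak n}\cap\mathcal O=\bar Pe$. The centralizer of $e$ lies in $\bar P$, so $g\in\bar P$. ∎

Fix a generic $e_0$ over $\mathbb Q$ for which all points of $Z_{e_0}$ are rational. By spreading out, Lemma 2.1 and the description of $Z_e$ and of the stabilizer remain valid in large characteristic $p$. For such $p$, the element $e_0$ and its stabilizer $S_5$ have good reduction. By Lang's theorem, the $M(\mathbb F_q)$-orbits of generic elements are then classified by the class $x\in S_5$ of Frobenius acting on $Z_e$.

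For an additive character $\psi$, put $\psi_e(n)=\psi(\langle e,\log n\rangle)$. This is a character of $N$.

## 3. The unramified integral

Let $F_v$ be a $p$-adic field with $p$ sufficiently large. Let $\mathfrak o$ be its ring of integers, $\varpi$ a uniformizer and $\mathbb F_q$ its residue field. Put $K=G(\mathfrak o)$ and $K_1=\ker(K\to G(\mathbb F_q))$. Let $\psi$ have conductor $\mathfrak o$, and give $N(\mathfrak o)$ volume 1. Let $e\in\mathfrak g_{-1}(\mathfrak o)$ have generic reduction, of class $x\in S_5$.

For $X\in\mathbb C^\times$, let $I(X)$ be the space of smooth functions on $G(F_v)$ with
$$f(bg)=(q^{-11/2}X)^{\operatorname{val}\omega(b)}f(g)\qquad(b\in P).$$
Let $f^\circ_X$ be its normalized spherical vector. Define
$$J(X)=\int_{N(F_v)}f_X^\circ(w_0n)\,\psi_e(n)^{-1}\,dn,\qquad D(X)=\prod_{(j,d)}\bigl(1-q^{-(d+1)/2}X^j\bigr).$$
The integral converges for small $|X|$. Put $Y=q^{-1/2}X$, and let $\rho$ be the standard four-dimensional representation of $S_5$.

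**Theorem 3.** $\displaystyle J(X)=\frac{D(X)}{\det(1-Y\rho(x))}.$

We use the intertwining operator $\mathcal M(X):I(X)\to I(X^{-1})$, given by $\mathcal Mf(g)=\int_Nf(w_0ng)\,dn$. It is rational in $X$. The Gindikin–Karpelevich product telescopes to give
$$\mathcal Mf_X^\circ=c(X)f^\circ_{1/X},\qquad c(X)=D(X)\prod_{(j,d)}\bigl(1-q^{(d-1)/2}X^j\bigr)^{-1}.\tag{2}$$
Define the *height* $h(n)\in\mathbb Z_{\ge0}$ by $f_X^\circ(w_0n)=(q^{-11/2}X)^{h(n)}=(q^{-5}Y)^{h(n)}$. Then $c(X)$ is the generating series of the cosets in $N(F_v)/N(\mathfrak o)$ by height. Only the trivial coset has height 0.

### 3.1. A finite Radon transform

Let $\mathcal V$ be the space of functions on $P(\mathbb F_q)\backslash G(\mathbb F_q)$. Let $\psi'$ be the character of $N(\mathbb F_q)$ induced by $\psi_{e/\varpi}$. By Lemma 2.1, the $\psi'$-eigenspace of $\mathcal V$ is a line. It is spanned by a function $\phi$ supported on the open cell, with $\phi(w_0)=1$.

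**Lemma 3.1.** *We have $\sum_{n\in N(\mathbb F_q)}\phi(w_0ng)=\epsilon(x)\,q^{44}\phi(g)$, where $\epsilon(x)=\pm1$. Moreover, $\epsilon(x)=-1$ for some $x$.*

*Proof.* For $\sigma\in\operatorname{Irr}W$, let $U_\sigma$ be the corresponding constituent of $\operatorname{Ind}_{B(\mathbb F_q)}^{G(\mathbb F_q)}1$. Its dimension is a polynomial in $q$, of valuation $a_\sigma$ and degree $A_\sigma$. We use three known facts.

1. The central element $T_{w_0}$ of the Hecke algebra acts on the $U_\sigma$-isotypic part by $\pm q^{120-(a_\sigma+A_\sigma)/2}$. The sign is the scalar by which $w_0$ acts in $\sigma$ [Lu1, Ch. 5].
2. The wave front set of $U_\sigma$ is the special orbit attached to the family of $\sigma\otimes\mathrm{sgn}$, and has dimension $2A_\sigma$. It is the unique orbit of largest dimension having a generalized Gelfand–Graev representation that contains $U_\sigma$ [Lu2, §11].
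3. The family attached to $E_8(a_7)$ is stable under $\otimes\,\mathrm{sgn}$ and has $(a,A)=(16,104)$. It contains the Springer representation $\phi_{7168,17}$ of $E_7(a_5)$. This representation occurs in $\operatorname{Ind}_{W_M}^W1$, and $w_0$ acts on it by $(-1)^{17}$ [Car, Ch. 13], [Al].

The generalized Gelfand–Graev representations of $\mathcal O$ are the representations $\operatorname{Ind}_N^G\psi'$, as $x$ varies.

By multiplicity one, $\phi$ lies in a single constituent $U_\sigma$ of $\mathcal V$. Fact 2 gives $A_\sigma\ge104$, while $U_\sigma\subset\mathcal V$ gives $A_\sigma\le\dim G/P=104$. So the wave front set of $U_\sigma$ is $\mathcal O$, and $T_{w_0}\phi=\pm q^{60}\phi$. Since $M$ has 16 positive roots, $T_{w_0}$ acts on $\mathcal V$ as $q^{16}$ times the operator in the lemma.

Finally, by facts 2 and 3, the representation $\sigma=\phi_{7168,17}$ arises in this way for some $x$. ∎

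### 3.2. The functional equation

Lift $\phi$ to a $K_1$-fixed vector $\phi_X\in I(X)$. By multiplicity one, $\mathcal M\phi_X=m(X)\phi_{1/X}$, where
$$m(X)=\int_N\phi_X(w_0nw_0)\,dn$$
is rational in $X$. Only $N(\mathfrak o)$ contributes at $X=0$, so $m(0)=\epsilon(x)q^{44-104}$.

**Lemma 3.2.** *The function $J$ is a polynomial of degree $40$, with constant term $1$ and leading coefficient $\epsilon(x)q^{-60}$. It satisfies*
$$m(X)J(X)=c(X)\,X^{40}J(1/X).\tag{3}$$

*Proof.* Put $t=\omega(\varpi)$ and $N_1=t^{-1}N(\mathfrak o)t$. The group $U=t^{-1}N(\mathfrak o)K_1t$ factors as $N_1\cdot t^{-1}(K_1\cap\bar P)t$, and the second factor lies in $K$.

The character $\psi'$ transports to a character of $U$ that is $\psi_e$ on $N_1$ and trivial on the second factor. Its eigenspace in $I(X)$ is spanned by
$$\varphi_X=(q^{-11/2}X)^{-20}\,t^{-1}\phi_X .$$
This function is supported on $Pw_0N_1$. It satisfies $\varphi_X(w_0)=1$, because $w_0t^{-1}=tw_0$ and $(\omega,\omega)=20$.

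The vector $\int_{N_1}\psi_e(n)^{-1}\,n f^\circ_X\,dn$ lies in this eigenspace. Applying the functional $f\mapsto\int_Nf(w_0n)\psi_e(n)^{-1}dn$ identifies it as $J(X)\varphi_X$. Evaluating at $w_0$ gives
$$J(X)=\sum_{n\in N_1/N(\mathfrak o)}\psi_e(n)^{-1}(q^{-5}Y)^{h(n)}.\tag{4}$$
This is a polynomial with $J(0)=1$.

Now apply $\mathcal M$ to the same vector. Since $\mathcal M\varphi_X=X^{-40}m(X)\varphi_{1/X}$, we obtain (3). Letting $X\to0$ in (3) gives the degree and the leading coefficient. ∎

**Lemma 3.3.** *The operator $\mathcal M(X)$, and hence $m(X)$, is holomorphic for $|X|>1$.*

*Proof.* Suppose there is a pole with $|X|=q^{-\sigma}$ and $\sigma<0$. Compose the leading Laurent coefficient with evaluation at $1$. This gives a nonzero $B$-eigenfunctional on $I(X)$, of normalized real exponent $-\sigma\omega-\rho_M$. It kills the functions supported in the open cell, because on those the integral is entire.

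The Bruhat filtration of the Jacquet module therefore provides $y\in W^M$, attached to a non-open cell, with
$$y(\sigma\omega-\rho_M)=-\sigma\omega-\rho_M .$$
Pairing with $\omega$ gives $\sigma\,(y\omega+\omega,\omega)=(y\rho_M,\omega)\ge0$. But $y\omega\ne-\omega$, so the left side is negative. ∎

### 3.3. The extremal argument

**Lemma 3.4.** *The polynomial $J$ divides $D$. The quotient $Q=D/J$ has degree $4$ and divides $\prod_{j=2}^5(1-Y^j)$.*

*Proof.* Let $\mu(R)$ be the sum of $\log_q|\xi|$ over the roots $\xi$ of a polynomial $R(X)$. By Lemma 3.2, $\mu(J)=60$.

By (1), $D$ has 44 roots, each with $\log_q|\xi|\ge\frac12$, and $\mu(D)=62$. The roots with $\log_q|\xi|=\frac12$ are exactly those of $\prod_{j=2}^5(1-Y^j)$.

The denominator in (2) has no zero with $|X|>1$. So (3) and Lemma 3.3 give
$$\operatorname{ord}_\xi J-\operatorname{ord}_{1/\xi}J\le\operatorname{ord}_\xi D\qquad(|\xi|>1).$$
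The left side is also at most $\operatorname{ord}_\xi J$. With $H=\gcd(J,D)$, it follows that
$$60=\sum_{|\xi|>1}\bigl(\operatorname{ord}_\xi J-\operatorname{ord}_{1/\xi}J\bigr)\log_q|\xi|\ \le\ \mu(H)\ \le\ 62-\tfrac12(44-\deg H)\ \le\ 60 .$$
Equality holds throughout. Hence $\deg H=40$, and the four remaining roots of $D$ have $\log_q|\xi|=\frac12$. ∎

Both $D$ and $J$ lie in $\mathbb Z[1/p][Y]$, so $Q$ is a product of cyclotomic polynomials. Comparing leading coefficients gives
$$Q=1-\tau Y+\kappa Y^2-\epsilon\tau Y^3+\epsilon Y^4,\qquad \kappa=\epsilon\kappa,\tag{5}$$
where $\epsilon=\epsilon(x)$, and $\tau=\tau(x)$ and $\kappa=\kappa(x)$ are integers.

### 3.4. The linear term

**Lemma 3.5.** $\tau(x)=\operatorname{tr}\rho(x)$.

*Proof.* Let $\Omega\subset\mathfrak g_1(\mathbb F_q)$ be the set of nonzero tensors $u\otimes(a\wedge b)$. Put
$$\mathsf g=\#\mathrm{Gr}(2,5)(\mathbb F_q)=1+q+2q^2+2q^3+2q^4+q^5+q^6 .$$
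By (2), the number of cosets of height one is
$$q^{10}+q^9+2q^8+2q^7+q^6-q^4-2q^3-2q^2-q-1=(q^4-1)\,\mathsf g=\#\Omega .$$
For a root $\beta$ of degree one, the root element $x_\beta(\varpi^{-1})$ has height one, by a calculation in $SL_2$. So do its $M(\mathfrak o)$-conjugates, and their residues in $\mathfrak g_1(\mathbb F_q)$ cover $\Omega$. The cosets of height one are therefore in bijection with $\Omega$, via the residue.

Fix $[u]\in\mathbb P^3(\mathbb F_q)$. The corresponding part of the character sum over $\Omega$ is $q\,i(u)-\mathsf g$, where $i(u)$ is the number of planes isotropic for $e(u)$.

- If $e(u)$ has rank 4, then $i(u)=(1+q^2)(1+q+q^2+q^3)$. The contribution is $-1-q^2$.
- If $e(u)$ has rank 2, then $i(u)=\mathsf g-q^6$. The contribution is $q^5-1-q^2$.

Sum over $[u]$ and divide by $q^5$. The coefficient of $Y$ in $J$ is then
$$\bigl(\#Z_e(\mathbb F_q)-1\bigr)-\bigl(q^{-1}+2q^{-2}+2q^{-3}+q^{-4}+q^{-5}\bigr).$$
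The second bracket, with its minus sign, is the coefficient of $Y$ in $D$. Hence $\tau=\#Z_e(\mathbb F_q)-1$. ∎

### 3.5. Identification of $Q$

**Lemma 3.6.** *The functions $\epsilon$ and $\kappa$ are virtual characters of $S_5$.*

*Proof.* For $n\in N_1/N(\mathfrak o)$, let $r_e(n)\in\mathbb F_q$ be the reduction of $\varpi\langle e,\log n\rangle$. Conjugation by $\omega(\mathfrak o^\times)$ preserves heights and scales $r_e$. So by (4), the coefficient of $Y^i$ in $J$ is $q^{-5i}a_i(x)$, where
$$a_i(x)=\#\{h=i,\ r_e=0\}-\#\{h=i,\ r_e=1\}.$$

Form the same two finite sets for $e_0$ over the unramified extension of degree 60, whose ring of integers we call $\mathfrak o'$. They carry commuting actions of $S_5$ and of the Frobenius $\mathrm{Fr}$. By Lang's theorem we may take $e=ge_0$, with $g\in M(\mathfrak o')$ and $g^{-1}\mathrm{Fr}(g)=x$. Again by Lang's theorem, Frobenius-fixed cosets have rational representatives. Thus $a_i(x)$ is the trace of $x\,\mathrm{Fr}$ on the difference of the two permutation modules.

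It follows that $a_i$ is a combination of irreducible characters of $S_5$ with algebraic integer coefficients. These coefficients are rational, because $a_i$ and the characters of $S_5$ are rational-valued. So $a_i$ is a virtual character.

Consequently $\epsilon$ and $\kappa$ are $\mathbb Z[1/p]$-combinations of characters. They are integer-valued and $p\nmid120$, so they are virtual characters. ∎

*Proof of Theorem 3.* For $x=1$ we have $\tau=4$, so $Q=(1-Y)^4$. Thus $\epsilon$ is a virtual character of norm one with $\epsilon(1)=1$. It is nontrivial by Lemma 3.1, so $\epsilon=\mathrm{sgn}$.

For odd $x$, formula (5) gives $\kappa=0$. Then $Q$ is determined by $\tau$, and equals $\det(1-Y\rho(x))$.

For even $x\neq1$, inspect the quartic divisors of $\prod_{j=2}^5(1-Y^j)$ with $\epsilon=1$.

- For a double transposition, $\tau=0$ forces $Q=(1-Y^2)^2$.
- For a 3-cycle, $\tau=1$ forces $Q=(1-Y)(1-Y^3)$.
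- For a 5-cycle, $\tau=-1$ leaves $1+Y+Y^2+Y^3+Y^4$ and $(1+Y+Y^2)(1+Y^2)$. Since $\kappa$ is a virtual character, $\kappa(x)\equiv\kappa(1)=6\pmod5$. This selects the first.

In each case $Q=\det(1-Y\rho(x))$. ∎

## 4. The Eisenstein series

For a local or global quasi-character $\eta$, define $\mathrm{Re}\,\eta$ by $|\eta|=|\cdot|^{\mathrm{Re}\,\eta}$. Let $I_P(\eta)$ be the normalized induction of $\eta\circ\omega$ from $P$ to $G$. Let $\mathcal E(g,f,s)$ be the Eisenstein series attached to a holomorphic section $f$ of $I_P(\chi|\cdot|^s)$.

**Proposition 4.1.** *For every smooth holomorphic section $f$, the series $\mathcal E(g,f,s)$ is holomorphic in $0\le\mathrm{Re}\,s<\frac12$.*

The unramified case is contained in [He]; see also [HS]. We need arbitrary sections at all places.

For a character $\lambda$ of $T$, write $\lambda_\beta=\lambda\circ\beta^\vee$. Then $I_P(\eta)\subset I_B(\lambda)$, where $\lambda_\beta=\eta^j|\cdot|^{-\ell}$ for $\beta$ of degree $j$ and level $\ell$.

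Let $R(w,\lambda)$ be the intertwining operators with Langlands' normalization [KS]. They satisfy the cocycle relation and preserve the spherical vector at almost all places. The local rank one operator for $\beta$ is holomorphic if $L(1,\lambda_\beta)$ is finite. It is invertible if $L(1,\lambda_\beta^{-1})$ is finite as well.

Let $0<\sigma=\mathrm{Re}\,\eta<\frac12$. Let $w_M$ be the longest element of $W_M$, and put $\mu=w_M\lambda$, so that $\mu_\beta=\eta^j|\cdot|^{\ell}$. Let $u\in W$ be the shortest element for which $\mathrm{Re}\,u\mu$ is dominant. It depends only on $\sigma$.

**Lemma 4.2.** *At every place, the image of $R(w_Mu^{-1},u\mu)$ is $I_P(\eta)$.*

*Proof.* The image of $R(w_M,\mu)$ is $I_P(\eta)$. So we are done if $R(u^{-1},u\mu)$ is invertible. Otherwise $L(1,\mu_\beta)=\infty$ for some root $\beta$ of degree $j>0$.

*Step 1: the possible cases.* At a complex place, let $(z/|z|)^{\pm k}$, with $k\ge0$, be the angular part of $\eta$. At other places put $k=0$. The pole forces
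$$j(\sigma+k/2)+\ell\in\mathbb Z_{\le-1}.$$
Hence $j\theta\in\mathbb Z$, where $\theta=\sigma+\frac{k+1}2\notin\frac12\mathbb Z$. So $j\in\{3,4,5\}$. The lowest levels in these degrees are $-\frac72$, $-3$ and $-\frac32$. This leaves the four cases in the table below, with $k=1$ in the second and $k=0$ in the others.

If $\gamma$ has degree $j'$, a pole of $L(1,\mu_\gamma^{\pm1})$ likewise forces $j'\theta\in\mathbb Z$. So every root with a non-invertible rank one operator lies in the subsystem $\Psi$ of roots of degree $0$ or $\pm j$.

The simple roots of $\Psi$ are those of $M$, together with the lowest root of degree $j$. The table gives $\mathrm{Re}\,\mu$ in standard coordinates on the component containing that root. It also defines a subsystem $\Psi_0$.

| $(j,\sigma)$ | component | $\mathrm{Re}\,\mu$ | $\Psi_0$: roots in the |
|---|---|---|---|
| $(3,\frac16)$ | $A_8$ | $(4,3,2,1,0;\,3,2,1,0)$ | last 8 coordinates ($A_7$) |
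| $(3,\frac13)$ | $A_8$ | $(3,2,1,0,-1;\,\frac32,\frac12,-\frac12,-\frac32)$ | last 7 coordinates ($A_6$) |
| $(4,\frac14)$ | $D_5$ | $(\frac52,\frac32,\frac12,-\frac12,-\frac32)$ | last 3 coordinates ($A_3$) |
| $(5,\frac1{10})$ | $A_4$ | $(2,1,0,-1;\,0)$ | last 4 coordinates ($A_3$) |

Every positive root of $\Psi$ on which $\mathrm{Re}\,\mu$ is negative lies in $\Psi_0$.

Moreover, $\Psi_0$ is a Levi subsystem of $\Phi$. Indeed, the only possible simply laced enlargement of the same rank is $A_7\subset E_7$, of lattice index 2. This is excluded because $\mathbb ZA_7$ is a direct summand of $\mathbb ZA_8$, which has index 3 in $\mathbb Z\Phi$.

*Step 2: reduction to $\Psi_0$.* Regard the operators as maps $R(C'|C)$ between the representations induced from $\mu$ using different positive systems $C,C'$ of $\Phi$. Such a map is invertible when $C\cap\Psi=C'\cap\Psi$. We may therefore index the representations by positive systems of $\Psi$.

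Let $\Psi^+$ be the standard positive system. Let $\Psi^{d}$ be obtained from it by reversing the roots on which $\mathrm{Re}\,\mu<0$. Let $\Psi'$ be obtained from $\Psi^+$ by reversing the roots of $M$ that lie in $\Psi_0$.

We must show that $R(w_M\Psi^+|\Psi^d)$ and $R(w_M\Psi^+|\Psi^+)$ have the same image. Both factor through the holomorphic operator $R(w_M\Psi^+|\Psi')$. It suffices to compare the images of $R(\Psi'|\Psi^d)$ and $R(\Psi'|\Psi^+)$.

These three positive systems differ only inside $\Psi_0$. Choose a generic point on the face of the $\Psi^+$-chamber cut out by $\Psi_0$. It defines a parabolic subgroup of $G$ whose Levi factor has root system $\Psi_0$. Both operators are induced from this Levi factor. There they depend only on the derived group, so we may compute on $GL_n$.

*Step 3: the computation on $GL_n$.* The image of $R(\Psi'|\Psi^+)$ is induced from a character of a maximal Levi subgroup. In the four cases, its type is $(4,4)$, $(3,4)$, $(3,1)$ and $(3,1)$.

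In the first, second and fourth cases the inducing character is unitary up to twist, so the induced representation is irreducible. In the third case the two inducing exponents differ by $1$, whereas reducibility requires a difference of at least $2$. See [Ze] and [HL] for these facts over $p$-adic and archimedean fields.

The image of $R(\Psi'|\Psi^d)$ is contained in this irreducible representation. It is nonzero, because the long operator from the dominant chamber is nonzero and factors through it. So the two images agree. ∎

*Proof of Proposition 4.1.* By [La], $\mathcal E$ is a meromorphic family of continuous maps on smooth sections. It therefore suffices to treat $K$-finite sections. Holomorphy on $\mathrm{Re}\,s=0$ is Langlands' theorem [MW, VI.2].

Fix $s_0$ with $0<\sigma=\mathrm{Re}\,s_0<\frac12$. Let $\lambda_0$ be the character attached to $\eta_0=\chi|\cdot|^{s_0}$. Write $\lambda=\lambda_0+\nu$ for its unramified twists, with $\nu\in\mathbb C^8$ small. The line $\nu=t\omega$ corresponds to $s=s_0+t$.

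*Step 1: the constant term.* Put $w_1=w_Mu^{-1}$. For a flat $K$-finite section $b$ of $I_B(w_1^{-1}\lambda)$ and $w\in W$, set
$$f_w(\nu)=R(ww_1,w_1^{-1}\lambda)\,b .$$
These are holomorphic near $\nu=0$, since $\mathrm{Re}\,w_1^{-1}\lambda_0$ is dominant.

The section $f_1(t\omega)$ lies in $I_P(\eta_0|\cdot|^t)$. By Lemma 4.2, such sections generate all $K$-finite holomorphic sections near $t=0$. It suffices to treat them.

Write $\Lambda(\xi)=\Lambda(0,\xi)$ and $\xi^*=\xi^{-1}|\cdot|$, so that $\Lambda(\xi)=\varepsilon(\xi)\Lambda(\xi^*)$. Put
$$r(\xi)=\frac{\Lambda(\xi)}{\varepsilon(\xi)\Lambda(\xi|\cdot|)},\qquad r_w(\lambda)=\prod_{\beta>0,\ w\beta<0}r(\lambda_\beta).$$
Then $r(\xi)r(\xi^{-1})=1$, $r(1)=-1$ and $r(|\cdot|^{-1})=0$. The constant term of $\mathcal E$ along $B$ is
$$C(t)=\sum_{w\in W^M}r_w(\lambda_0+t\omega)\,f_w(t\omega).$$
The series $\mathcal E$ has cuspidal support on $B$, so it is holomorphic wherever $C$ is [MW, I.4]. We work at a fixed $g\in G(\mathbb A)$.

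*Step 2: denominators on the line.* For $w\in W^M$, let $n_{j,\ell}$ be the number of roots of degree $j>0$ and level $\ell$ that $w$ makes negative. Their root spaces span a subspace stable under the lowering operator of the principal $\mathfrak{sl}_2$ of $M$. Hence $n_{j,\ell}\le n_{j,\ell-1}$ for $\ell>0$.

Up to $\varepsilon$-factors, and with $\eta=\eta_0|\cdot|^t$,
$$r_w(\lambda_0+t\omega)=\prod_{j,\ell}\Lambda\bigl(\eta^j|\cdot|^{1-\ell}\bigr)^{\,n_{j,\ell-1}-n_{j,\ell}}.\tag{6}$$
Thus only characters of real part greater than 1 occur in the denominator.

*Step 3: moving the critical zeros.* Let $\Xi$ be the finite set of characters $\lambda_{0,\beta}|\cdot|^i$, with $\beta\in\Phi$ and $i\in\mathbb Z$, whose real part lies in $(0,1)$.

Near $\Xi$, choose a holomorphic square root $\vartheta$ of $\varepsilon$ with $\vartheta(\xi)\vartheta(\xi^*)=1$. This is possible because $\varepsilon(\xi)=1$ when $\xi=\xi^*$: quadratic Hecke characters have root number one.

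Replace $\Lambda$ by $\Lambda+y\vartheta$ near $\Xi$, and leave it unchanged near the other characters that occur. The functional equation is preserved. Let $r^y$, $r_w^y$ and $C^y$ be the resulting functions, with the $f_w$ unchanged.

By (6), $C^y(t)$ is a polynomial in $y$ with meromorphic coefficients. So it suffices to prove that $C^y$ is holomorphic at $t=0$ for all but finitely many $y$. We may therefore assume that $\Lambda+y\vartheta$ has no zero on $\Xi$.

*Step 4: counting hyperplanes.* This step follows the pattern of [HO]. Put
$$\widetilde C(\nu)=\sum_{w\in W}r^y_w(\lambda)f_w(\nu),\qquad \mathcal A=\{\beta>0:\lambda_{0,\beta}=|\cdot|\},\qquad \mathcal B=\{\beta>0:\lambda_{0,\beta}=1\}.$$
Near $0$, the only possible singularities of $\widetilde C$ are simple poles along $(\nu,\beta)=0$ for $\beta\in\mathcal A$.

If $\lambda_\beta=1$, then $R(s_\beta,\lambda)=1$ and $r^y_{s_\beta}(\lambda)=-1$ at generic such $\lambda$, by conjugation to a simple root. So for $\beta\in\mathcal B$, the terms $w$ and $ws_\beta$ cancel on $(\nu,\beta)=0$. Therefore
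$$\widetilde C(\nu)\prod_{\beta\in\mathcal A}(\nu,\beta)\prod_{\beta\in\mathcal B}(\nu,\beta)^{-1}$$
is holomorphic near $0$.

All roots in $\mathcal A\cup\mathcal B$ have positive degree. On the line $\nu=t\omega$, the terms with $w\notin W^M$ vanish, since they contain the factor $r(|\cdot|^{-1})$. Hence $C^y$ has a pole of order at most $\#\mathcal A-\#\mathcal B$.

Suppose $\mathcal A$ contains a root of degree $j$. Then $\eta_0^j=|\cdot|^{j\sigma}$ and $j\sigma\in\frac j2+\mathbb Z$. In this degree, $\mathcal A$ consists of the roots of level $j\sigma-1$, and $\mathcal B$ of those of level $j\sigma$. By (1),
$$0<j\sigma\le\tfrac j2-1\le\tfrac{d-1}2$$
for every pair $(j,d)$. So every $\mathfrak{sl}_2$-constituent of $\mathfrak g_j$ contains the level $j\sigma$. Hence $\#\mathcal A\le\#\mathcal B$. ∎

## 5. Proof of Theorem 1

Choose a generic $e\in\mathfrak g_{-1}(F)$ with $Z_e\cong\operatorname{Spec}E$, and a nontrivial character $\psi$ of $F\backslash\mathbb A$. Let $S$ be a sufficiently large finite set of places. Take a flat factorizable section $f$ that is spherical outside $S$.

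Unfold the $\psi_e$-Fourier coefficient for large $\mathrm{Re}\,s$. By Lemma 2.1, only the open cell contributes. Theorem 3 gives
$$\int_{N(F)\backslash N(\mathbb A)}\mathcal E(n,f,s)\,\psi_e(n)^{-1}dn=\frac{L^S(s+\frac12,\rho_E\otimes\chi)}{\prod_{(j,d)}L^S\bigl(js+\frac{d+1}2,\chi^j\bigr)}\prod_{v\in S}J_v(s),\tag{7}$$
where $J_v(s)=\int_{N(F_v)}f_{v,s}(w_0n)\psi_e(n)^{-1}dn$.

Fix $s_0$ with $0\le\mathrm{Re}\,s_0<\frac12$. For $v\in S$, choose $f_v$ with small support in the open cell, so that $J_v$ is entire and $J_v(s_0)\neq0$.

The left side of (7) is holomorphic at $s_0$ by Proposition 4.1. All factors of the denominator converge absolutely at $s_0$, except possibly $L^S(2s+1,\chi^2)$. Local Artin factors have no zeros or poles in the right half-plane.

It follows that $\Lambda(s+\frac12,\rho_E\otimes\chi)$ is holomorphic at $s_0$, apart from a possible simple pole when $\chi'=\chi|\cdot|^{s_0}$ satisfies $\chi'^2=1$. In that case $\chi'$ and $\chi'\circ N_{E/F}$ both have root number one. Their $L$-functions vanish to even order at $\frac12$, so the quotient cannot have a simple pole there.

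This proves holomorphy of $\Lambda(s,\rho_E\otimes\chi)$ for $\frac12\le\mathrm{Re}\,s<1$. The functional equation gives the rest of the strip.

Outside the strip, $\Lambda(s,\chi)$ has no zeros. A pole there would require a nontrivial character $\chi|\cdot|^{it}$ that is trivial on norms from $E$. This is impossible if $\chi=1$. By class field theory, it is also impossible if $E/F$ is not cyclic. ∎

## 6. Proof of Theorem 2

Now let $G=GL_n$, acting on row vectors, and let $w_0$ be the antidiagonal permutation matrix. After shifting $s$, assume that $\chi$ is trivial on the diagonally embedded $\mathbb R_{>0}$. Fix $s_0$ in the critical strip.

For factorizable $\varphi\in\pi$, $\varphi'\in\tilde\pi$ and $\Theta\in\mathcal S(\mathbb A^n)$, Rankin–Selberg theory [JPSS, Ja] gives
$$I(s)=\int_{G(F)\backslash G(\mathbb A)}\varphi(x)\varphi'(x)\sum_{\xi\in F^n\setminus0}\Theta(\xi x)\,\chi(\det x)|\det x|^s\,dx=\prod_vZ_v(s).$$
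Each quotient $Z_v(s)/L(s,\pi_v\times\tilde\pi_v\otimes\chi_v)$ is entire and equals 1 for almost all $v$. It can be made nonzero at $s_0$ using $K_v$-finite vectors. With such data,
$$\operatorname{ord}_{s_0}I=\operatorname{ord}_{s_0}\Lambda(s,\pi\times\tilde\pi\otimes\chi).\tag{8}$$

### 6.1. Test data at one place

Fix a finite place $v$ at which $\pi$ and $\chi$ are unramified.

**Lemma 6.1.** *There are $\varphi_v,\varphi_v',\Theta_v$ and $f_v\in C_c^\infty(G(F_v))$ with the following properties.*

1. *$Z_v/L_v$ has no zero in $0<\mathrm{Re}\,s<1$.*
2. *$\pi_v(f_v)$ is the rank one operator $\langle\,\cdot\,,\varphi_v'\rangle\varphi_v$.*
3. *If $f_v(g)\Theta_v(\xi)\neq0$, then $g$ is regular semisimple and $\xi$ is a cyclic vector for $g$.*

*Proof.* Let $\bar B$ be the lower triangular Borel subgroup and $K_1$ the first congruence subgroup. Since $\pi_v$ is generic and unramified, it is a full principal series $\operatorname{Ind}_{\bar B}^G(\nu_1,\dots,\nu_n)$. We order the characters so that $\mathrm{Re}\,\nu_1\le\dots\le\mathrm{Re}\,\nu_n$. Realize $\tilde\pi_v$ as $\operatorname{Ind}_{\bar B}^G(\nu_n^{-1},\dots,\nu_1^{-1})$.

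Let $\varphi_v$ and $\varphi'_v$ be nonzero $K_1$-fixed vectors supported on $\bar BK_1$ and $\bar Bw_0K_1$ respectively. Put $\mathbf 1=(1,\dots,1)$, and let $\Theta_v$ be the characteristic function of $\mathbf 1+\varpi\mathfrak o^n$.

The triple $(\bar B,\bar Bw_0,\mathbf 1)$ has an open orbit and trivial stabilizer. The main theorem of [LLSS] gives, up to a nowhere vanishing factor,
$$\int_{G(F_v)}\varphi_v(g)\varphi_v'(w_0g)\Theta_v(\mathbf 1g)\,\chi_v(\det g)|\det g|^s\,dg=Z_v(s)\prod_{i<k}\gamma(s,\nu_i\nu_k^{-1}\chi_v).$$
This holds when $\mathrm{Re}\,s+\mathrm{Re}\,\nu_i-\mathrm{Re}\,\nu_k$ is less than 1 for $i<k$ and positive for $i\ge k$. With our ordering, it holds throughout the strip.

By Hensel's lemma, the integrand is a nonzero multiple of the characteristic function of $K_1$. So $Z_v/L_v$ is a nowhere vanishing factor times
$$\prod_{i<k}L(1-s,\nu_k\nu_i^{-1}\chi_v^{-1})^{-1}\prod_{i\ge k}L(s,\nu_i\nu_k^{-1}\chi_v)^{-1}.$$
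This has no zero in the strip, which proves property 1.

For diagonal $t$ with $|t_1|\le\dots\le|t_n|$, let $h_t$ be the characteristic function of $K_1tK_1$, divided by its volume. We have $h_t*h_{t'}=h_{tt'}$, so the $\pi_v(h_t)$ span a finite-dimensional commutative algebra.

A direct computation shows that $\varphi_v$ is a common eigenvector, with eigenvalues $\nu(t)\delta_B^{1/2}(t)$. Likewise, $\varphi_v'$ is an eigenvector of the transposed operators, with the same eigenvalues. Both eigenspaces are lines. Indeed, they inject into the corresponding eigenspaces of the Jacquet modules, and second adjointness identifies these with $\operatorname{End}_G(\pi_v)$ and $\operatorname{End}_G(\tilde\pi_v)$.

Take a nonzero element of the algebra that is killed by the maximal ideal of this eigenvalue. Its image is $\mathbb C\varphi_v$ and the image of its transpose is $\mathbb C\varphi'_v$. It is therefore a multiple of the operator in property 2.

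Multiplying by one more $h_t$, we obtain $f_v$ supported on double cosets with $|t_1|<\dots<|t_n|$. Every element of such a double coset is $K_1$-conjugate to a diagonal matrix with distinct entries [Cas]. The $K_1$-translates of vectors in the support of $\Theta_v$ have all coordinates nonzero. This proves property 3. ∎

### 6.2. The geometric expansion

Use Lemma 6.1 at $v$, and choose the other data so that (8) holds. Complete $f_v$ to a test function that acts on $\pi$ as $\langle\,\cdot\,,\varphi'\rangle\varphi$.

By [BLZZ, Theorem 1.1 and §3], there is a multiplier that preserves this action and annihilates the rest of the $L^2$-spectrum with central character $\omega_\pi$. It is built from archimedean multipliers and spherical Hecke operators away from $v$. We obtain a Schwartz function $f=f_v\otimes f^v$ whose automorphic kernel is $\varphi(x)\varphi'(y)$. Thus
$$\varphi(x)\varphi'(x)=\sum_{\gamma\in G(F)}f^\flat(x^{-1}\gamma x),\qquad f^\flat(g)=\int_{\mathcal D}f(zg)\,\omega_\pi(z)\,dz .$$
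Here $\mathcal D$ is a fundamental domain for $F^\times\backslash\mathbb A^\times$, chosen as the product of $\mathbb R_{>0}$ and a relatively compact set. On $|\det g|=1$, the function $f^\flat$ is rapidly decreasing at infinity and compactly supported in the finite adeles.

Insert this expansion into $I(s)$. By Lemma 6.1, only pairs $(\gamma,\xi)$ with $\gamma$ regular semisimple and $\xi$ cyclic contribute. The group $G(F)$ acts freely on such pairs. The orbits are indexed by the separable monic polynomials $\mathsf p$ of degree $n$ with $\mathsf p(0)\ne0$.

Let $\gamma_{\mathsf p}$ be the companion matrix and $e_1=(1,0,\dots,0)$. Then
$$I(s)=\sum_{\mathsf p}O_{\mathsf p}(s),\qquad O_{\mathsf p}(s)=\int_{G(\mathbb A)}f^\flat(x^{-1}\gamma_{\mathsf p}x)\,\Theta(e_1x)\,\chi(\det x)|\det x|^s\,dx.\tag{9}$$

*Absolute convergence.* Put $g=x^{-1}\gamma_{\mathsf p}x$ and $\xi=e_1x$. Then $\mathsf p$ is the characteristic polynomial of $g$, and $x$ has rows $\xi,\xi g,\dots,\xi g^{n-1}$. So $(\mathsf p,x)$ is a polynomial function of $(g,\xi)$.

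Therefore $|f^\flat(g)\Theta(\xi)|$ is bounded by a rapidly decreasing function of $(\mathsf p,x)\in\mathbb A^n\times M_n(\mathbb A)$, compactly supported in the finite adeles. By comparison with the Godement–Jacquet integral, the sum and integral in (9) converge absolutely together for $\mathrm{Re}\,s>n$.

*Individual terms.* Identify $F^n$ with $E=F[t]/(\mathsf p)=\prod E_i$. The centralizer of $\gamma_{\mathsf p}$ is $E^\times$. Hence
$$O_{\mathsf p}(s)=\int_{\mathbb A_E^\times\backslash G(\mathbb A)}f^\flat(x^{-1}\gamma_{\mathsf p}x)\,\chi(\det x)|\det x|^s\left[\int_{\mathbb A_E^\times}\Theta(ax)\,\chi(Na)|Na|^s\,d^\times a\right]dx .$$
The bracket is a Tate integral. It is an entire multiple of $\prod_i\Lambda(s,\chi\circ N_{E_i/F})$. After multiplication by $(s(s-1))^n$, it is polynomially bounded in $x$ and in vertical strips.

The outer integral is that of a rapidly decreasing function over a closed orbit. So $(s(s-1))^nO_{\mathsf p}(s)$ is entire and polynomially bounded in vertical strips. The hypothesis of Theorem 2(a) gives
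$$\operatorname{ord}_{s_0}O_{\mathsf p}\ \ge\ \operatorname{ord}_{s_0}\Lambda(s,\chi).\tag{10}$$

*Convergence in the strip.* Let $A$ be the Gram matrix of the trace form of $E$, so that $\gamma_{\mathsf p}A=A\,{}^t\gamma_{\mathsf p}$. Apply Tate's functional equation and substitute $x\mapsto A\,{}^tx^{-1}$. This shows that $O_{\mathsf p}(s)$ equals the analogous integral at $1-s$, formed with $f^\flat({}^tg)$, $\widehat\Theta$ and $\chi^{-1}$.

Hence the suprema of $\bigl|e^{s^2}(s(s-1))^nO_{\mathsf p}(s)\bigr|$ on the two lines $\mathrm{Re}\,s=n+1$ and $\mathrm{Re}\,s=-n$ are summable over $\mathsf p$. By the maximum principle, (9) converges locally uniformly in the critical strip.

It follows that (10) holds with $I$ in place of $O_{\mathsf p}$. Together with (8), this proves part (a).

For $n=5$, the hypothesis of (a) holds by Theorem 1 and by the solvable cases [MR]. Outside the strip, $\Lambda(s,1)$ has no zeros, and its poles at $0$ and $1$ cancel those of $\Lambda(s,\pi\times\tilde\pi)$. This proves part (b). ∎
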